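\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{defi}{Definition}
\newcommand{\theoremname}{}
\newtheorem*{namedtheorem}{\theoremname}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BH}{\mathbb H}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CT}{\mathcal T}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\D}{\partial}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\PMap}{PMap}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Injections of non-orientable mapping class groups]{Injections of mapping class groups of non-orientable surfaces}
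\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a closed non-orientable surface of genus at least $25$. We show that every injective homomorphism from a finite index subgroup of the mapping class group of $N$ to the mapping class group of any surface of finite type is induced by a finite covering.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the ways in which the mapping class group of a non-orientable surface can sit inside another mapping class group. For a connected surface $S$ of finite type, orientable or not and possibly with punctures, write $\Map(S)$ for the group of isotopy classes of all its homeomorphisms.

Coverings are the obvious source of embeddings. If $p:S\to N$ is a finite covering of closed hyperbolic surfaces, then a finite index subgroup of $\Map(N)$ lifts to a subgroup of $\Map(S)$. For the orientation double cover the whole group lifts \cite{BC}. Our main result is that in large genus there are no other embeddings, whatever the target.

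\begin{thm}\label{main}
Let $N$ be a closed non-orientable surface of genus $g\ge25$, let $\Gamma\subset\Map(N)$ have finite index, and let $S$ be a connected surface of finite type. If $\rho:\Gamma\to\Map(S)$ is an injective homomorphism, then $S$ is closed and there is a finite unbranched covering $p:S\to N$, unique up to homotopy, such that $p\circ\rho(\gamma)$ is homotopic to $\gamma\circ p$ for all $\gamma\in\Gamma$.
\end{thm}

\begin{cor}\label{cor}
For $N$ as above, some finite index subgroup of $\Map(N)$ embeds in $\Map(S)$ if and only if $S$ is closed and $\chi(S)/\chi(N)$ is a positive integer, which is even if $S$ is orientable. In particular, the Birman exact sequence of $N$ does not virtually split.
\end{cor}

The genus cannot be arbitrary in Theorem \ref{main}: for $g=3$ the group $\Map(N)\simeq\mathrm{GL}_2\BZ$ is virtually free. We do not claim that $25$ is optimal, and we do not treat punctured $N$ or homomorphisms with infinite kernel.
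\medskip

It is a well-known expectation that homomorphisms between mapping class groups come from manipulations of surfaces; see the survey \cite{AS2}. In the non-orientable case, Atalan and Szepietowski \cite{AtS} determined the automorphisms of $\Map(N)$, and Szepietowski \cite{Sz2} dealt with homomorphisms from the whole group to non-orientable targets of smaller genus. The result closest to ours is due to Irmak and Paris \cite{IP}, who proved Theorem \ref{main} for $S=N$, and did so for all $g\ge5$. For orientable surfaces, injections between groups of comparable size were classified by Ivanov and McCarthy \cite{IM}. Homomorphisms defined on the whole group were classified by Aramayona and Souto \cite{AS} and by De Pool \cite{DP}, under a linear and an exponential bound on the genus of the target, respectively. Embeddings induced by coverings were studied in \cite{ALS}, and the orientable case of the last claim in Corollary \ref{cor} is a theorem of Chen and Salter \cite{CS}.

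Since the target is arbitrary, we cannot compare the sizes of multicurves in the two surfaces. We use complex analysis instead. The Teichm\"uller space of $N$ has no natural complex structure, and it may well have odd dimension. However, $N$ contains many large orientable subsurfaces $Y$, and a theorem of Daskalopoulos and Mese \cite{DM} shows that the relevant irreducible parts of the restriction of $\rho$ to the mapping class group of $Y$ come from holomorphic maps between Teichm\"uller spaces. Our main task is to understand these maps. In the next statement $\Phi(c)$ is the multicurve supporting the image of a power of the Dehn twist about $c$. The remaining terminology is recalled in Section \ref{sec prelim}.

\begin{thm}\label{local}
Let $Y$ be a once-punctured oriented surface of genus $12$. Let $F:\CT(Y)\to\CT(\Sigma)$ be holomorphic and equivariant under a homomorphism $\rho$, with pure image, defined on a finite index subgroup of $\PMap(Y)$. Let $Z\subset Y$ be a compact subsurface of genus $9$ with connected boundary, and let $\Pi$ be a component of $\Sigma\setminus\Phi(\D Z)$ containing a component of $\Phi(c)$ for some non-separating curve $c\subset Z$. Then there is a finite unbranched covering $p:\Pi\to\inte Z$ with $p\circ\rho(\gamma)|_\Pi\simeq\gamma\circ p$ for all $\gamma$ in a finite index subgroup of $\PMap(Z)$.
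\end{thm}

Here is the idea of the proof. When we pinch a multicurve in $Y$, the surface $\Sigma$ breaks into pieces. Rigidity and irreducibility of holomorphic families \cite{IS,AAS,DPS} imply that each piece depends on a single component of the pinched surface. This gives a map from $\Sigma$ to the dual graph of the multicurve. From it we get a free quotient of the fundamental group of a certain algebraic surface, then a fibration of that surface, and finally the map $p$.

The danger is that the map to the dual graph might be null-homotopic, because parts of $\Sigma$ might ignore some of the handles of $Y$. We show that a holomorphic map which ignores a subsurface of genus two also ignores the point at which that subsurface is attached. Otherwise the first order term in the plumbing parameter would be a holomorphic affine connection on a closed surface of genus two. This is the obstruction behind Keel's example \cite{Keel} of a nef and big line bundle which is not semiample in characteristic zero.

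To deduce Theorem \ref{main} we glue the coverings provided by Theorem \ref{local}. We remove three subsurfaces of genus two from $N$ and cut the rest into hexagons. Each hexagon lies, together with the three subsurfaces, in an orientable part of $N$, and so it has well-defined lifts to $S$. These lifts turn out to tile $S$.
\medskip

Section \ref{sec prelim} collects what we need about holomorphic maps to Teichm\"uller space. Theorem \ref{local} is proved in Section \ref{sec local}, and Theorem \ref{main} and Corollary \ref{cor} in Section \ref{sec main}.

\section{Teichm\"uller space and holomorphic maps}\label{sec prelim}

In this section and the next, all surfaces are oriented and have negative Euler characteristic.

\subsection{Preliminaries}
We denote by $\PMap(W)$ the group of orientation preserving mapping classes of $W$ which fix the punctures and the boundary pointwise, by $\CT(W)$ the Teichm\"uller space of the punctured surface $\inte W$, and by $T_c$ the Dehn twist about $c$. When we restrict a mapping class to an invariant subsurface, we regard the latter as a punctured surface.

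A subgroup of $\PMap(\Sigma)$ is {\em pure} if the following holds whenever one of its elements has a power preserving a (possibly empty) multicurve: the element fixes each component and its sides, and its restriction to each complementary component is trivial or has infinite order. A subgroup is {\em sufficiently large} if it contains two independent pseudo-Anosov elements. We use the following facts from \cite{Ivanov} without further mention.
\begin{itemize}
\item There are pure subgroups of finite index, and restrictions of pure groups are pure.
\item Every pure group has a {\em reduction system}: an invariant multicurve such that the restriction to each complementary component is trivial or irreducible. The elements which are trivial on all components form an abelian group.
\item An irreducible pure group is cyclic or sufficiently large. A sufficiently large pure group has finite centralizer, and its non-trivial normal subgroups are sufficiently large.
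\end{itemize}

The next lemma is known \cite{Bridson,Putman2}. We include the short proof for the reader's convenience.

\begin{lem}\label{lem twist}
If $W$ has genus at least $2$ and $A\subset\PMap(W)$ has finite index, then every homomorphism $A\to\BZ$ kills the boundary multitwists contained in $A$.
\end{lem}

\begin{proof}
The group $\PMap(W)$ is a central extension of $\PMap(\inte W)$ by the boundary twists. Up to sign, its Euler classes are the cotangent classes $\psi_i$ at the corresponding punctures. If the claim failed, the five term exact sequence and the transfer would give a rational linear relation between the $\psi_i$. Pull it back to the configuration space of $n$ points on a closed surface $C$ of the same genus, where $n$ is the number of punctures of $\inte W$. There $\psi_i$ is the canonical class of the $i$-th factor. The classes in $H^2(C^n;\BQ)$ which vanish on the configuration space are the combinations of diagonals, and every non-trivial such combination has a non-zero component in some $H^1(C)\otimes H^1(C)$. So there is no relation.
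\end{proof}

\subsection{Holomorphic representatives}
Let $M$ be a smooth quasi-projective variety and $\tilde M\to\CT(\Sigma)$ a non-constant holomorphic map, equivariant under $\rho:\pi_1(M)\to\PMap(\Sigma)$. We need two facts about this situation.
\begin{itemize}
\item {\em Irreducibility:} the image of $\rho$ fixes no multicurve \cite[Theorem 1.2]{DPS}.
\item {\em Rigidity:} there is no other non-constant $\rho$-equivariant holomorphic map \cite{IS}, \cite[Proposition 3.2]{AAS}.
\end{itemize}
Existence will come from the following result \cite[Corollary 1.3]{DM}.

\begin{named}{Theorem (Daskalopoulos--Mese)}
Let $M$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group, and let $\rho:\pi_1(M)\to\PMap(\Sigma)$ have sufficiently large image. If there is an equivariant map $\tilde M\to\CT(\Sigma)$ of finite Weil-Petersson energy, then there is an equivariant pluriharmonic map $\tilde M\to\CT(\Sigma)$. It is holomorphic or anti-holomorphic if it has real rank at least $3$ at some point.
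\end{named}

\begin{prop}\label{prop holo}
Let $Y$ be a punctured surface of genus at least $3$ and let $A\subset\PMap(Y)$ be pure and of finite index. Suppose that $\rho:A\to\PMap(\Sigma)$ has pure, sufficiently large image and is injective on a subgroup $H\simeq\BZ^3$. Then, up to reversing the orientation of $\Sigma$, there is a $\rho$-equivariant holomorphic map $\CT(Y)\to\CT(\Sigma)$.
\end{prop}

\begin{proof}
The manifold $M=\CT(Y)/A$ has a complete K\"ahler metric of finite volume which is bi-Lipschitz to the Poincar\'e model near the Deligne-Mumford boundary \cite{LSY}. We first construct a map of finite energy.

Near a boundary point where $a_1,\dots,a_k$ are pinched, write the plumbing parameters as $\exp(2\pi i\tau_j)$. The local fundamental group is $A\cap\langle T_{a_1},\dots,T_{a_k}\rangle$. By Bridson's theorem \cite{Bridson,AS}, $\rho$ sends multitwists to roots of multitwists, and hence by purity to multitwists. So the local group is mapped to the group of twists about some multicurve $f_1,\dots,f_m$, by a rational matrix $(m_{lj})$. For a large constant $R$, the formula
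$$\tau_l'=\sum_jm_{lj}\re\tau_j+i\Big(R+\sum_j|m_{lj}|\im\tau_j\Big)$$
defines an equivariant Lipschitz map between products of hyperbolic half-planes. Compose it with the map which plumbs a fixed surface with nodes $f_l$ using the parameters $\exp(2\pi i\tau'_l)$. Plumbing is holomorphic, and the Weil-Petersson metric is bounded by a multiple of the Kobayashi metric \cite{McMullen}. We thus get an equivariant Lipschitz map near our boundary point. Near interior points we take locally constant maps.

The Weil-Petersson metric is geodesically convex and negatively curved. We can therefore patch finitely many of these maps by geodesic interpolation, using a partition of unity which is smooth on the orbifold compactification. The distance between two of the local maps grows at most linearly in the distance to a base point of $M$. Hence so does the norm of the differential of the patched map. As the cusps have exponentially small volume, the energy is finite.

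We thus have a pluriharmonic map. It induces a homotopy equivalence $\CT(Y)/H\to\CT(\Sigma)/\rho(H)$, and so it pulls back some closed $3$-form to a non-exact one. Its rank is therefore at least $3$ somewhere.
\end{proof}

\subsection{Regions and pieces}\label{subsec pieces}
From now on $Y$ is a punctured surface, $A\subset\PMap(Y)$ has finite index, $\rho:A\to\PMap(\Sigma)$ has pure image, and $F:\CT(Y)\to\CT(\Sigma)$ is holomorphic and $\rho$-equivariant.

The induced map of moduli spaces extends to the Deligne-Mumford compactifications \cite{Imayoshi,dJO}. Together with the Picard-Lefschetz formula this gives the following standard picture. For a curve $a\subset Y$ and $n>0$ with $T_a^n\in A$, the class $\rho(T_a^n)$ is a positive multitwist about a possibly empty multicurve $\Phi(a)$. For a multicurve $\sigma$ put $\Phi(\sigma)=\bigcup_{a\in\sigma}\Phi(a)$. Then $F$ extends continuously to the augmented Teichm\"uller spaces, and it maps the stratum where $\sigma$ is pinched holomorphically to the stratum where $\Phi(\sigma)$ is pinched.

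We call the components of $Y$ cut along $\sigma$ {\em regions}, and the components of $\Sigma\setminus\Phi(\sigma)$ {\em pieces}. A region is {\em big} if it has genus at least $2$. For a region $W$, let $A_W\subset\PMap(W)$ be the preimage of $A$. This group preserves every piece, and we say that $W$ {\em moves} a piece if $A_W$ acts non-trivially on it. By purity, this notion is insensitive to passing to finite index subgroups. Each piece $\Pi$ comes with an equivariant holomorphic map
$$F_\Pi:\prod_W\CT(W)\to\CT(\Pi).$$

\begin{lem}\label{lem one}
A piece $\Pi$ is moved by at most one region, and $F_\Pi$ does not depend on the regions which do not move $\Pi$.
\end{lem}

\begin{proof}
If $F_\Pi$ is constant on some slice $\CT(W)\times\{z\}$, then $A_W$ fixes a point of $\CT(\Pi)$ and so acts trivially on $\Pi$. If $F_\Pi$ is non-constant on some slice, then $W$ moves $\Pi$ by irreducibility. Hence, if $W$ moves $\Pi$, then $F_\Pi$ is non-constant on all these slices. By rigidity it does not depend on $z$, and so no other region moves $\Pi$.
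\end{proof}

\begin{lem}\label{lem edge}
Let $a\in\sigma$ and $f\in\Phi(a)$. Every big region adjacent to $a$ moves a piece adjacent to $f$. In particular, if $a\cup a'\subset\sigma$ is adjacent to three distinct big regions, then $\Phi(a)$ and $\Phi(a')$ have no common component.
\end{lem}

\begin{proof}
If such a region $W$ moves no piece adjacent to $f$, then the amount of twisting about $f$ is a homomorphism $A_W\to\BZ$. It does not kill the powers of $T_a$, contrary to Lemma \ref{lem twist}. The second claim follows from Lemma \ref{lem one}, since $f$ has only two sides.
\end{proof}

Say that $\sigma$ is {\em roomy} if all regions are big and no curve has the same region on both sides. Suppose that $Y$ has genus at least $8$ and that $a\ne a'$ belong to a roomy multicurve. Then $Y\setminus(a\cup a')$ is either connected of genus at least $6$, or has three big components, or has two big components one of which has genus at least $4$. Lemma \ref{lem edge} applies directly unless $a$ and $a'$ join the same two regions. In that case we can cut $Y\setminus(a\cup a')$ further into three big regions adjacent to $a\cup a'$. Either way, $\Phi(a)$ and $\Phi(a')$ have no common component.

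So, by Lemmas \ref{lem one} and \ref{lem edge}, each component of $\Phi(\sigma)$ belongs to $\Phi(a)$ for a unique $a\in\sigma$, and the pieces on its two sides are moved by the regions on the two sides of $a$. As soon as some piece is moved, we get a map
\begin{equation}\label{eq graph}
\kappa_\sigma:\Sigma\to G_\sigma
\end{equation}
to the dual graph of $\sigma$. It sends collars of the curves in $\Phi(a)$ across the edge $a$, and the rest of each piece to the region which moves it. Passing to a smaller roomy multicurve corresponds to collapsing edges.

\subsection{Two facts about families}
Let $\CX\to T$ and $\CC\to T$ be holomorphic families of closed Riemann surfaces $X_t$ and $C_t$ over a contractible complex manifold. Suppose that $C_t$ has genus at least $2$ and that $\CX$ has a holomorphic section $e$.

\begin{lem}\label{lem spread}
Let $L:H_1(X_t;\BZ)\to H_1(C_t;\BZ)$ be non-zero. The set of those $t$ for which $L$ is induced by a holomorphic map $X_t\to C_t$ is a closed analytic subset of $T$, and the map is unique. If this set is all of $T$, then the map depends holomorphically on $t$.
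\end{lem}

\begin{proof}
It is an analytic condition that $L$ induce a holomorphic homomorphism $L_t$ of Jacobians. If it does, then a map $\pi$ inducing $L$ with $\pi(e)=z$ is given by $\pi(w)-z=L_t(w-e)$, and it exists if and only if $L_t(X_t-e)\subset C_t-z$. The pairs $(t,z)$ with this property form an analytic subset of $\CC$. It projects properly to $T$, and injectively because no non-zero translation of the Jacobian preserves $C_t$. The claims follow.
\end{proof}

\begin{lem}\label{lem divisor}
Let $\CC\to\CT_h$ be the universal family of closed surfaces of genus $h\ge3$. Every non-zero effective divisor $B\subset\CC\times_{\CT_h}\CC$ which is invariant under the mapping class group meets the diagonal $\Delta$.
\end{lem}

\begin{proof}
Suppose not. For a very general fiber $C$ the Jacobian has endomorphism ring $\BZ$, and so the line bundle of $B$ on $C\times C$ has the form $(L_1\boxtimes L_2)(k\Delta)$. Restricting to $\Delta$ we get $L_1\otimes L_2=K_C^k$. Add to $B$ its image under the exchange of the factors. The resulting divisor has line bundle $\big((K_C\boxtimes K_C)(2\Delta)\big)^k$, with $k>0$, and by semicontinuity this holds for every $C$. The bundle is canonically trivial on $\Delta$, so the divisor is cut out by a unique section equal to $1$ there. Near $\Delta$, the $k$-th root of this section is a symmetric bidifferential
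$$\left(\frac1{(z-w)^2}+\frac{s(z)}6+O(z-w)\right)dz\,dw,$$
and $s$ is a projective connection on $C$. We have found an equivariant holomorphic section of the bundle of projective structures over $\CT_h$.

Its difference with the Fuchsian section is an invariant $(1,0)$-form $\vartheta$ on $\CT_h$, and $\bar\D\vartheta$ is a non-zero multiple of the Weil-Petersson K\"ahler form \cite{ZT,McMullen}. Since $h\ge3$, the manifold covers of moduli space of finite degree contain compact curves. Integrating over one of them contradicts Stokes' theorem.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{sec local}

We keep the notation of Section \ref{subsec pieces}. The first two parts of this section rule out that $\Sigma$ ignores parts of $Y$. In the last two we construct the covering.

\subsection{Subsurfaces which act trivially}
A {\em block} is a compact subsurface of genus $2$ with connected boundary. If $U\subset Y$ is a block, let $Y/U$ be the surface obtained by collapsing $U$ to an unmarked point.

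\begin{prop}\label{prop push}
Suppose that $Y$ has genus at least $3$ and that $U\subset Y$ is a block with $\rho(A_U)=1$. Then $\rho$ is trivial on the kernel of $A_{Y\setminus U}\to\PMap(Y/U)$.
\end{prop}

\begin{proof}
We have $\Phi(\D U)=\emptyset$. By Lemma \ref{lem one}, on the stratum where $\D U$ is pinched $F$ is given by a holomorphic map $F_0:\CT(Y\setminus U)\to\CT(\Sigma)$. It is enough to prove that $F_0$ is constant on the fibers of $\CT(Y\setminus U)\to\CT(Y/U)$. Indeed, the kernel in question preserves these fibers, so its image under $\rho$ then fixes a point.

Fix $C\in\CT(Y/U)$, a coordinate disk $\{|z|<1\}$ in $C$, and a closed surface $\BH^2/\Lambda$ of genus $2$. For $|y|<\frac12$, $\zeta\in\BH^2$ and $0<|t|<\epsilon\im\zeta$, with $\epsilon$ small, consider the M\"obius transformation
$$m(w)=y+\frac t{w-\zeta}.$$
The set $m^{-1}\{\frac34<|z|\le\infty\}$ is a small disk around $\zeta$, and it embeds in $\BH^2/\Lambda$. Remove $m^{-1}\{|z|\ge1\}$ from $\BH^2/\Lambda$ and $\{|z|\le\frac34\}$ from $C$, and glue what is left by $m$. The result is a complex structure on $Y$ which depends holomorphically on $(y,\zeta,t)$ and is marked up to $\PMap(U)$.

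Evaluate $F$ at the $k=[\PMap(U):A_U]$ markings modulo $A_U$, realize $\CT(\Sigma)$ as a bounded domain in $\BC^n$, and add up the $k$ values. This gives a bounded holomorphic function $\Psi(y,\zeta,t)$. As $t\to0$ the curve $\D U$ gets pinched, and each summand tends to $F_0(C,y)$. Writing $\phi(y)=kF_0(C,y)$, we thus have
$$\Psi(y,\zeta,t)=\phi(y)+t\,\Psi_1(y,\zeta)+O(t^2).$$

The glued surface does not change if we replace $m$ by $m\circ\gamma^{-1}$ with $\gamma\in\Lambda$. Computing the value at $\infty$, the pole and the residue of $m\circ\gamma^{-1}$, we get
$$\Psi\left(y+t\frac{\gamma''(\zeta)}{2\gamma'(\zeta)},\ \gamma(\zeta),\ t\gamma'(\zeta)\right)=\Psi(y,\zeta,t).$$
Comparing the coefficients of $t$ yields
$$\Psi_1(y,\zeta)=\Psi_1(y,\gamma(\zeta))\,\gamma'(\zeta)+\frac{\phi'(y)}2\cdot\frac{\gamma''(\zeta)}{\gamma'(\zeta)}.$$
If some coordinate of $\phi'(y)$ is non-zero, we obtain a holomorphic function $h$ on $\BH^2$ with $h=(h\circ\gamma)\gamma'+\gamma''/\gamma'$ for all $\gamma\in\Lambda$. Then the form $h\,d\zeta+2\,\D\log\im\zeta$ descends to the closed surface $\BH^2/\Lambda$, and its differential is a non-zero multiple of the area form. This is impossible. Hence $\phi'=0$, as required.
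\end{proof}

\subsection{Crossing a bounding pair}

\begin{lem}\label{lem cross}
Suppose that $\sigma=\alpha_1\cup\alpha_2$ is a pair of non-separating curves which cuts $Y$ into two regions of genus at least $4$, and that $\Phi(\alpha_1)\neq\emptyset$. Then $\kappa_\sigma$ maps some loop in $\Sigma$ with non-zero degree to the circle $G_\sigma$.
\end{lem}

\begin{proof}
We claim that every piece is adjacent to both $\Phi(\alpha_1)$ and $\Phi(\alpha_2)$. Granting this, we can walk through $\Sigma$ crossing the two multicurves alternately. Such a walk eventually closes up, and its image in $G_\sigma$ never backtracks.

Every piece is adjacent to $\Phi(\sigma)$. So, by symmetry, suppose that a piece $P$ is adjacent to $f\in\Phi(\alpha_1)$ but not to $\Phi(\alpha_2)$. Let $V$ be the region which moves $P$, let $V'$ be the other one, and choose a block $U\subset V'$. Now $P$ is also a piece for the single curve $\alpha_1$, so we have a holomorphic map $\CT(Y\setminus\alpha_1)\to\CT(P)$. The group $A_U$ acts trivially on $P$. By Proposition \ref{prop push}, the action on $P$ of an element of $A$ supported off $\alpha_1\cup U$ depends only on its image in the mapping class group of $(Y\setminus\alpha_1)/U$.

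In this last surface, choose an ambient isotopy which drags the point $U/U$ into $V$ and close to $\alpha_1$. Pull back $\alpha_2$, together with a curve parallel to $\alpha_1$ which cuts off the new position of the point. We get a multicurve $\sigma'=\alpha_0\cup\alpha_1\cup\alpha_2'$ in $Y$, disjoint from $U$, with three big regions:
\begin{itemize}
\item $R$, between $\alpha_1$ and $\alpha_0$, which contains $U$;
\item $V_\flat$, between $\alpha_0$ and $\alpha_2'$;
\item $V'_\flat$, between $\alpha_2'$ and $\alpha_1$.
\end{itemize}
In $(Y\setminus\alpha_1)/U$, the curve $\alpha_0$ is peripheral, $\alpha_2'$ is isotopic to $\alpha_2$, and $V_\flat$ is isotopic to $V$. Hence the twists about $\alpha_0$ and $\alpha_2'$ act trivially on $P$, so that $P$ is a piece for $\sigma'$, and $P$ is moved by $V_\flat$. But the two pieces adjacent to $f$ are moved by $R$ and $V'_\flat$, by Lemma \ref{lem edge}. This contradicts Lemma \ref{lem one}.
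\end{proof}

\subsection{A holomorphic map between the fibers}
Assume now that $Y$, $Z$, $\Pi$ and $c$ are as in Theorem \ref{local}. Fix a block $U\subset Y\setminus Z$, so that $Y/U$ has genus $10$. The piece $\Pi$ is moved by $Z$, and hence not by $Y\setminus Z$. It is therefore contained in a component $\Sigma_1$ of $\Sigma\setminus\Phi(\D U)$. This component is moved by $Y\setminus U$, and we have a holomorphic map
$$F_1:\CT(Y\setminus U)\to\CT(\Sigma_1).$$

Note that $\Phi(\D U)\ne\emptyset$. Otherwise $\Sigma=\Sigma_1$ and $\rho(A_U)=1$. If $c'$ bounds a pair of pants with $c$ and $\D U$, then Proposition \ref{prop push} would give $\Phi(c')=\Phi(c)\neq\emptyset$. This is impossible because $c\cup c'$ is roomy. So we can fix a curve $e\in\Phi(\D U)$ which separates $\Sigma_1$ from a piece moved by $U$. We choose a base point $*$ in the latter piece, next to $e$. We write $\bar\Sigma_1$ for the closed surface obtained by filling in the punctures of $\Sigma_1$, and also denote by $e$ the point of $\bar\Sigma_1$ corresponding to this curve.

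Put $\alpha_1=c$ and choose $\alpha_2\subset Z$ so that $\alpha_1\cup\alpha_2$ bounds a subsurface of $Z$ of genus $4$. Outside of it choose non-separating curves $\alpha_3,\alpha_4\subset Y/U$ which together bound a subsurface of genus $2$. The multicurve $\theta=\alpha_1\cup\dots\cup\alpha_4$ cuts $Y/U$ into regions of genus $4$, $2$ and $2$, and its dual graph $G$ has free fundamental group of rank $2$. Seen in $Y$, the multicurve $\theta$ is roomy, and \eqref{eq graph} gives a homomorphism
$$\lambda_0:\pi_1(\Sigma,*)\to\pi_1(G).$$
It kills the peripheral loops of $\Sigma_1$, so it induces a homomorphism on $\pi_1(\bar\Sigma_1,e)$. Let $a\in H^1(G;\BZ)$ count how often a loop runs through the edge $\alpha_1$, and let $u\in H^1(\bar\Sigma_1;\BZ)$ be its pull-back. Lemma \ref{lem cross}, applied to $F_\Pi:\CT(Z)\to\CT(\Pi)$, shows that
\begin{equation}\label{eq loop}
u(\ell)\ne0\quad\text{for some loop }\ell\subset\Pi.
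\end{equation}

A point of $\CT(Y\setminus U)$ is a closed Riemann surface $C$ of genus $10$ with two marked points: the puncture $x$ of $Y$ and the point $y=U/U$. We also regard $a$ as a class on $C$.

\begin{prop}\label{prop map}
There is a homomorphism $L:H_1(\bar\Sigma_1;\BZ)\to H_1(C;\BZ)$ with $L^*a=u$ which, at every point of $\CT(Y\setminus U)$, is induced by a holomorphic map $\bar\Sigma_1\to C$. Here $\bar\Sigma_1$ has the complex structure given by $F_1$.
\end{prop}

We will use the following consequence of Arapura's description of cohomology jump loci \cite[Proposition V.1.7]{Arapura}, applied to the characters pulled back from the free group.

\begin{named}{Theorem (Arapura)}
Let $X$ be a smooth quasi-projective variety and $\lambda$ a homomorphism from $\pi_1(X)$ onto a non-abelian free group $\mathbb F$. Then there is a morphism $q:X\to B$ onto a smooth curve with $\lambda^*H^1(\mathbb F;\BQ)\subset q^*H^1(B;\BQ)$.
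\end{named}

\begin{proof}[Proof of Proposition \ref{prop map}]
Fix $(C,x)$ with $C$ non-hyperelliptic and with simple Jacobian, and let $y$ vary. The map $F_1$ defines a family $X\to C'$ with fiber $\bar\Sigma_1$ over a finite unbranched cover $\nu:C'\to C\setminus x$. It has the section $e$, so that
$$\pi_1(X)=\pi_1(\bar\Sigma_1,e)\rtimes\pi_1(C').$$
For a path $\gamma$ in $C\setminus x$, write $\bar\gamma$ for its image in $G$. We claim that
\begin{equation}\label{eq conj}
\lambda_0(\gamma w\gamma^{-1})=\bar\gamma\,\lambda_0(w)\,\bar\gamma^{-1}\quad\text{for all }w\in\pi_1(\bar\Sigma_1,e)\text{ and }\gamma\in\pi_1(C').
\end{equation}

To see this, let $\gamma$ be any path in $C\setminus x$ from $y$ to a point off $\theta$. Dragging $y$ along $\gamma$ and pulling back $\theta$, we get a roomy multicurve $\theta_\gamma\subset Y\setminus U$ with dual graph $G$. The point $*$ lies in a piece moved by the region containing $U$, which is the endpoint of $\bar\gamma$. So \eqref{eq graph} gives a homomorphism $\lambda_\gamma$ from $\pi_1(\Sigma,*)$ to the fundamental group of $G$ based at that vertex.

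Suppose that $\gamma'$ is obtained by prolonging $\gamma$ across a single curve $\alpha_i$. Then $\sigma=\theta_\gamma\cup\theta_{\gamma'}$ is roomy, and $G_\sigma$ is $G$ with the edge $\alpha_i$ subdivided. The new vertex is the region containing $U$, and it is the image of $*$. We obtain $\lambda_\gamma$ and $\lambda_{\gamma'}$ from $\kappa_\sigma$ by collapsing one or the other half of the subdivided edge. Hence they differ by conjugation by the edge $\alpha_i$. By induction, $\lambda_0=\bar\gamma\lambda_\gamma\bar\gamma^{-1}$. Finally, if $\gamma\in\pi_1(C')$, then an element of $A$ which pushes $U$ along $\gamma$ carries $\theta_\gamma$ to $\theta$. As \eqref{eq graph} is natural, we get $\lambda_\gamma(\gamma w\gamma^{-1})=\lambda_0(w)$. This proves \eqref{eq conj}.

By \eqref{eq conj}, the maps $\lambda_0$ and $\gamma\mapsto\bar\gamma$ combine to a homomorphism $\lambda:\pi_1(X)\to\pi_1(G)$, whose image has finite index. Arapura's theorem gives $q:X\to B$ and $\beta\in H^1(B;\BQ)$ with $q^*\beta=\lambda^*a$. The map $h=q\circ e:C'\to B$ satisfies $h^*\beta=\nu^*a\ne0$, so it is not constant. Since $\nu^*a$ has no residues at the punctures, neither has $\beta$. We may therefore regard $\nu$ and $h$ as maps between closed surfaces, still with $h^*\beta=\nu^*a$.

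It follows that $\nu^*H^1(C;\BQ)\cap h^*H^1(B;\BQ)$ is a non-zero Hodge substructure. The Jacobian of $C$ is simple, so this is all of $\nu^*H^1(C;\BQ)$. Thus the pull-back to $C'$ of every holomorphic $1$-form on $C$ descends to $B$. Ratios of such forms generate the function field of $C$, and hence $\nu=r\circ h$ for a holomorphic map $r:B\to C$. As $h^*$ is injective, $r^*a=\beta$. The restriction of $r\circ q$ to any fiber of $X$ is now a holomorphic map $\bar\Sigma_1\to C$ which pulls back $a$ to $u$.

We have found such a map at every point of $\CT(Y\setminus U)$ outside a countable union of proper analytic subsets. There are only countably many possibilities for the induced map $L$ on homology, and $L\neq0$ by \eqref{eq loop}. By Lemma \ref{lem spread} and Baire's theorem, a single $L$ works everywhere.
\end{proof}

\subsection{The covering}
It remains to pinch $\D Z$ and to exclude branching.

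\begin{proof}[Proof of Theorem \ref{local}]
Let $(C_Z,z)\in\CT(Z)$ be any point, where $C_Z$ is closed and $z$ is the marked point. Choose a sequence in $\CT(Y\setminus U)$ converging to a point where exactly $\D Z$ is pinched and whose component corresponding to $Z$ is $(C_Z,z)$. The curve $\D Z$ is essential in the closed surface of genus $10$. So the closed hyperbolic surfaces $C_n$, based on the geodesic $\alpha_1$, converge geometrically to $C_Z\setminus z$. Likewise, the images of our sequence under $F_1$, based on the loop $\ell$ from \eqref{eq loop}, converge to $\Pi$ with the structure $F_\Pi(C_Z,z)$.

The maps from Proposition \ref{prop map} are $1$-Lipschitz, and by \eqref{eq loop} the image of $\ell$ meets $\alpha_1$. Hence a subsequence converges to a holomorphic map
$$p:\Pi\to C_Z\setminus z.$$
It extends to a map $\bar\Pi\to C_Z$ of closed surfaces. The induced map on homology is non-zero and is determined by $L$. By Lemma \ref{lem spread}, these maps form a holomorphic family over $\CT(Z)$. The translates of this family under $A_Z$ are again families of non-constant maps $\bar\Pi\to C_Z$. By the theorem of de Franchis there are only finitely many of those, so our family is equivariant under a finite index subgroup.

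In the total space of the family $\bar\Pi$, the preimage of the section $z$ is a divisor supported on the sections given by the punctures of $\Pi$. So the punctures mapping to $z$, and the local degrees at them, are the same at all points of $\CT(Z)$. Consequently the other punctures and the remaining part of the ramification divisor are disjoint from the preimage of $z$. Their image is a divisor in the universal curve over $\CT(Z)$ which misses the section $z$. It has finitely many translates under the mapping class group. Their sum descends to an invariant divisor in $\CC\times_{\CT_9}\CC$ which misses the diagonal. By Lemma \ref{lem divisor} it is zero.

This means that all punctures of $\Pi$ map to $z$ and that there is no other branching. So $p$ is a finite unbranched covering. Its homotopy class is constant over $\CT(Z)$, and equivariance of the family gives $p\circ\rho(\gamma)|_\Pi\simeq\gamma\circ p$ for $\gamma$ in a finite index subgroup.
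\end{proof}

\section{Main results}\label{sec main}

Let $N$, $\Gamma$, $S$ and $\rho$ be as in Theorem \ref{main}. Then $\chi(S)<0$, since $\Gamma$ contains $\BZ^2$. Until Section \ref{subsec end} we assume that $S$ is orientable. We will use repeatedly that non-abelian subgroups of $\pi_1(S)$ and of $\pi_1(N)$ have trivial centralizer.

\subsection{Charts and sheets}
A {\em chart} is a compact orientable subsurface $V\subset N$ with connected boundary and genus between $2$ and $8$. We continue to call charts of genus $2$ blocks. Since $g\ge25$, every chart lies in orientable subsurfaces $Z\subset Y\subset N$ with connected boundary, of genus $9$ and $12$. The kernel of $\PMap(Y)\to\Map(N)$ consists of powers of $T_{\D Y}$, because $\pi_1(Y)$ injects into $\pi_1(N)$ and is its own normalizer. For each of these subsurfaces, $\rho$ induces a homomorphism on a finite index subgroup of its mapping class group, which we still denote by $\rho$.

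\begin{defi}
A {\em sheet} over a chart $V$ is an isotopy class of compact, connected, incompressible subsurfaces $\Pi\subset S$ with the following property. There is a covering $p:\Pi\to V$ such that, for all $\gamma$ in a finite index subgroup of $\PMap(V)$, the class $\rho(\gamma)$ preserves $\Pi$ and $p\circ\rho(\gamma)|_\Pi\simeq\gamma\circ p$.
\end{defi}

Some of these classes $\rho(\gamma)$ are pseudo-Anosov on $\Pi$. So every curve which is periodic under all of them can be isotoped off $\Pi$. In particular, distinct sheets over $V$ are disjoint, and there are finitely many.

\begin{lem}\label{lem unique}
The covering $p:\Pi\to V$ of a sheet is unique up to homotopy.
\end{lem}

\begin{proof}
Let $p$ and $p'$ be two such coverings. They pull back an orientation of $V$ to the same orientation of $\Pi$, namely the one for which twists lift to positive multitwists. Pulling back complex structures, we get two holomorphic maps $\CT(V)\to\CT(\Pi)$ which are equivariant under the same homomorphism. By rigidity they agree. So, for every point of $\CT(V)$, both $p$ and $p'$ are realized by holomorphic coverings with the same domain. These differ by an element of the commensurator in $\mathrm{PSL}_2\mathbb R$ of the Fuchsian group of $V$. For a generic once-punctured surface of genus at least $2$, this group is non-arithmetic and maximal \cite{Greenberg,Singerman}. It is thus its own commensurator \cite{Margulis}, and the two coverings agree.
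\end{proof}

We write $S_V$ for the union of the sheets over $V$, and $p_V:S_V\to V$ for the resulting covering.

\begin{prop}\label{prop sheets}
For every chart $V$ we have $S_V\neq\emptyset$. If $W\subset V$ are charts, then $S_W=p_V^{-1}(W)$ and $p_W=p_V|_{S_W}$ up to isotopy.
\end{prop}

\begin{proof}
Choose $V\subset Z\subset Y$ as above. Let $\Gamma_Y\subset\PMap(Y)$ be a finite index subgroup on which $\rho$ is defined, such that both $\rho(\Gamma_Y)$ and the image $A$ of $\Gamma_Y$ in $\PMap(\inte Y)$ are pure. Cut $S$ along a reduction system of $\rho(\Gamma_Y)$.

Call a component $\Sigma$ {\em good} if the action of $\Gamma_Y$ on $\Sigma$ is injective on a subgroup isomorphic to $\BZ^3$. The image is then sufficiently large. So the central powers of $T_{\D Y}$ act trivially, and the action factors through $A$. By Proposition \ref{prop holo}, we can apply Theorem \ref{local} to any good $\Sigma$. If $p:\Pi\to\inte Z$ is a covering obtained in this way, then the components of the preimage of any chart in $\inte Z$ are sheets.

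We first show that the kernel of the action on some component $\Sigma$ has trivial image in $A$. If two normal subgroups of $\Gamma_Y$ have non-trivial image in $A$, then these images are sufficiently large and do not commute. So the intersection of the two subgroups also has non-trivial image. If our claim failed, the intersection of all the kernels would therefore have sufficiently large image. But this intersection is mapped by $\rho$ to an abelian group, which contradicts the injectivity of $\rho$ on $\Gamma$.

This component $\Sigma$ is good, and $\Phi(c)\ne\emptyset$ for every non-separating $c\subset Z$. The curves $c$ and $\D Z$ belong to a roomy multicurve, so $\Phi(c)$ has no component in common with $\Phi(\D Z)$. Theorem \ref{local} now gives $S_V\ne\emptyset$.

The components of $p_V^{-1}(W)$ are clearly sheets over $W$. Conversely, let $P$ be a sheet over $W$. It lies in one component $\Sigma$. Twists about three disjoint curves in $W$ show that $\Sigma$ is good. Moreover $P$ lies in one component $\Pi$ of $\Sigma\setminus\Phi(\D Z)$, and it contains a component of $\Phi(c)$ for every non-separating $c\subset W$. So Theorem \ref{local} gives a covering $p:\Pi\to\inte Z$. A finite index subgroup of $\PMap(W)$ acts trivially on $\Pi\setminus p^{-1}(W)$, and hence $P$ cannot be disjoint from $p^{-1}(W)$. It is thus one of its components, and it lies in a component of $p^{-1}(V)$, which is a sheet over $V$. The claim about the coverings follows from Lemma \ref{lem unique}.
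\end{proof}

Say that a map $p:S\to N$ is {\em adapted} to a chart $V$ if $p|_{S_V}$ is homotopic to $p_V$ as a map to $N$. By Proposition \ref{prop sheets}, it is then adapted to all charts contained in $V$.

\subsection{Tiling the target}
Let $\CW=(W_1,W_2,W_3)$ be disjoint blocks and let $M$ be the complement of their interiors. By an {\em arc} we mean a properly embedded arc in $M$ joining two different boundary components. A {\em hexagon} is an embedded disk in $M$ bounded alternately by three arcs and by three segments, one in each $\D W_i$.

The surface $M$ can be cut along arcs into hexagons. Indeed, three generic lines cut the projective plane into four triangles with the same three vertices. Taking connected sums along triangles, we get such a decomposition of every closed non-orientable surface, and it remains to remove disks around the vertices.

For an arc $\delta$, a regular neighborhood $V_\delta$ of the union of $\delta$ and the two blocks it joins is a chart of genus $4$. For a hexagon $H$, a regular neighborhood $V_H$ of $H\cup W_1\cup W_2\cup W_3$ is a chart of genus $6$.

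\begin{prop}\label{prop tile}
The surface $S$ is closed, and there is a covering $p_\CW:S\to N$ which is adapted to all the charts $V_\delta$ and $V_H$. Every map $S\to N$ adapted to all the $V_\delta$ is homotopic to $p_\CW$.
\end{prop}

\begin{proof}
Fix a complete hyperbolic metric of finite area on $S$. By Proposition \ref{prop sheets}, applied to some $V_H$, we can realize the $S_i=S_{W_i}$ as disjoint subsurfaces with geodesic boundary. Fix the coverings $p_i:S_i\to W_i$. If $V$ is one of the charts $V_\delta$ or $V_H$, we normalize $(S_V,p_V)$ by an isotopy so that it agrees with $(S_i,p_i)$ over each $W_i\subset V$.

{\em Lifting arcs.} Let $\delta$ be an arc and let $z\in\D S_i$ lie over its initial point. Let $\delta_z$ be the lift of $\delta$ under $p_{V_\delta}$ which starts at $z$. Its endpoint and its homotopy class relative to the endpoints do not depend on the normalization. Indeed, two normalizations differ by an isotopy whose final map restricts to a deck transformation of each component of the relevant $S_j$. This deck transformation is homotopic to the identity, and so it is the identity. The track of a point of $S_j$ under the isotopy then centralizes the fundamental group of its component, and so it is null-homotopic. In particular, $\delta_z$ can also be computed using $p_{V_H}$ for any hexagon $H$ with side $\delta$.

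Now let $p:S\to N$ be a map which equals $p_i$ on each $S_i$. The same argument with centralizers, this time in $\pi_1(N)$, shows that
\begin{equation}\label{eq adapted}
p\text{ is adapted to }V_\delta\iff p(\delta_z)\simeq\delta\text{ rel endpoints, for all }z.
\end{equation}
The lifts of the boundary of a hexagon $H$ bound disks. So if \eqref{eq adapted} holds for two of the arcs of $H$, then it holds for the third, and $p$ is adapted to $V_H$.

{\em Constructing the covering.} Fix a decomposition of $M$ into hexagons, and call its arcs {\em edges}. Attach to $S_1\sqcup S_2\sqcup S_3$ a copy of each component of $p_{V_H}^{-1}(H)$, for every hexagon $H$ of the decomposition, and glue these copies to each other along the arcs $\delta_z$. The result is a closed surface $\hat N$ with a covering $\hat N\to N$. There is a map $\iota:\hat N\to S$ which is the identity on the $S_i$ and sends each lifted edge to the corresponding $\delta_z$.

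We claim that $\iota$ is homotopic, relative to the $S_i$, to a homeomorphism. Let $\hat M\subset\hat N$ and $S_M\subset S$ be the complements of the interiors of the $S_i$. Lift one of the hexagons to the universal cover of a component of $S_M$. It meets three distinct boundary geodesics, and these span a right-angled hexagon. Slide the endpoints of the lifted edges along the boundary until they become orthogeodesics, and map each hexagon of $\hat M$ to its right-angled model.

The two hexagons adjacent to $\delta_z$ run along $\D S_i$ in opposite directions from $z$. Straightening does not change the order in which disjoint arcs to distinct boundary geodesics leave a given one. So the two right-angled hexagons lie on opposite sides of their common side. The straightened map $\hat M\to S_M$ is therefore a local homeomorphism which sends boundary to boundary. As $\hat M$ is compact, it is a covering of the components which it meets. Each circle in $\D S_M$ has exactly one preimage circle, which is mapped with degree one. Each component of $S_M$ has non-empty boundary, because $S$ is connected and the $S_i$ are not empty. Hence $\hat M\to S_M$ is a homeomorphism. Undoing the sliding in a collar of the boundary proves the claim.

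In particular $S$ is closed, and we get a covering $p_\CW:S\to N$ which extends the $p_i$ and satisfies \eqref{eq adapted} for all edges. Since the $S_i$ and the lifted edges carry $\pi_1(S)$, these properties determine $p_\CW$ up to homotopy.

{\em Other arcs.} It remains to prove \eqref{eq adapted} for an arbitrary arc $\delta$, say from $W_1$ to $W_2$. We use induction on the minimal number of its intersections with the edges. If there are none, then $\delta$ is isotopic to an edge. Otherwise, the first edge crossed by $\delta$ joins $W_2$ to $W_3$. Cut $\delta$ at the intersection point with this edge which is closest to $W_3$, and lead the two loose ends to $W_3$ on either side of the edge. We get two arcs with fewer intersections, which together with $\delta$ bound a hexagon. They satisfy \eqref{eq adapted} by induction, and hence so does $\delta$.
\end{proof}

\begin{lem}\label{lem change}
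If $W_1,\dots,W_4$ are disjoint blocks, then the coverings $p$ and $p'$ associated to $(W_1,W_2,W_3)$ and to $(W_1,W_2,W_4)$ are homotopic.
\end{lem}

\begin{proof}
We may assume that $p=p'$ on $S_1\cup S_2$. Choose a hexagon for the first triple whose chart $V_3$ misses $W_4$. Choose also a hexagon for the second triple whose chart $V_4$ misses $W_3$, with the same side joining $W_1$ to $W_2$.

Consider embedded arcs $\delta$ from $W_1$ to $W_2$ which either miss $W_3\cup W_4$, or lie in $V_3$, or lie in $V_4$. Both $p$ and $p'$ are adapted to $V_\delta$. For instance, if $\delta\subset V_3$, this holds for $p$ because $p$ is adapted to $V_3$, and for $p'$ because $\delta$ misses $W_4$. By \eqref{eq adapted}, $p$ and $p'$ agree up to homotopy relative to the endpoints on all $p$-lifts of these arcs.

The arcs carry, together with $W_1$ and $W_2$, the fundamental groups of $N\setminus(W_3\cup W_4)$, of $V_3$ and of $V_4$. To see this, view each of these surfaces as a disk with bands into which $W_1$ and $W_2$ have been inserted, and take one arc in the disk and one through each band. Hence they carry $\pi_1(N)$. It follows that their lifts and $S_1\cup S_2$ carry $\pi_1(S)$. So $p$ and $p'$ induce the same homomorphism of fundamental groups.
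\end{proof}

\subsection{Conclusion}\label{subsec end}
We can now prove the results stated in the introduction. The connectivity argument below is the one known as Putman's trick \cite{Putman1}.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $S$ is orientable. View $N$ as a sphere with $g$ crosscaps in a row, and let $c_i$ be the standard two-sided curve through the $i$-th and $(i+1)$-st crosscap. These curves form a chain. The group $\Map(N)$ is generated by the twists about the $c_i$ together with classes supported in a disk containing the first four crosscaps \cite{Chillingworth,Sz1}. For $i=1,\dots,5$ let $W_i$ be a regular neighborhood of $c_{5i-4}\cup\dots\cup c_{5i-1}$. These are five disjoint blocks, and each generator fixes at least three of them.

For $\gamma\in\Map(N)$, all triples among $\gamma(W_1),\dots,\gamma(W_5)$ define the same covering $p_\gamma$ up to homotopy, by Lemma \ref{lem change}. If $s$ is a generator, then $p_{\gamma s}$ and $p_\gamma$ are defined by a common triple. Hence all the $p_\gamma$ are homotopic to a single covering $p$.

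If $\gamma\in\Gamma$, then $\rho(\gamma)$ carries the sheets over a chart $V$ to the sheets over $\gamma(V)$, compatibly with their coverings. So $\gamma\circ p\circ\rho(\gamma)^{-1}$ has the property which characterizes $p_\gamma$ in Proposition \ref{prop tile}. This shows that $p\circ\rho(\gamma)\simeq\gamma\circ p$.

If $p'$ is another covering with this property, then the components of $p'^{-1}(V)$ are sheets over $V$. There are no others, since a finite index subgroup of $\PMap(V)$ acts trivially on their complement. So $p'$ is adapted to all charts, and $p'\simeq p$.

Suppose now that $S$ is not orientable, and let $\tilde S$ be its orientation double cover, with deck transformation $\tau$. Taking orientation preserving lifts, we get an injective homomorphism $\Gamma\to\Map(\tilde S)$ whose image commutes with $\tau$. So $\tilde S$ is closed and we have a covering $\tilde p:\tilde S\to N$ as above. By uniqueness, $\tilde p\circ\tau\simeq\tilde p$. Thus for every $t\in\pi_1(S)$ there is $p_*(t)\in\pi_1(N)$ with
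$$\tilde p_*(twt^{-1})=p_*(t)\,\tilde p_*(w)\,p_*(t)^{-1}\quad\text{for all }w\in\pi_1(\tilde S).$$
This element is unique, so $p_*$ is a homomorphism extending $\tilde p_*$. It is injective because $\pi_1(S)$ is torsion-free, and hence it is induced by a finite covering $p:S\to N$. Roots are unique in $\pi_1(N)$, so a homomorphism $\pi_1(S)\to\pi_1(N)$ is determined by its restriction to $\pi_1(\tilde S)$. Equivariance and uniqueness of $p$ therefore follow from those of $\tilde p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The conditions are necessary by Theorem \ref{main}, since an orientable cover of $N$ has even degree.

Conversely, write $\pi_1(N)=\langle x_1,\dots,x_g\mid x_1^2\cdots x_g^2\rangle$. Map it to $\BZ/d\BZ$ by sending $x_1$ to $1$, $x_2$ to $-1$, and the other generators to $0$. The kernel contains $x_3$, so it defines a non-orientable cover of degree $d$. Its orientation double cover has degree $2d$ over $N$. Thus every $S$ as in the statement covers $N$. The classes in $\Map(S)$ which are lifts of homeomorphisms of $N$ form a group which maps with finite kernel onto a finite index subgroup of $\Map(N)$. This map is injective on any torsion-free subgroup of finite index, and its inverse is the desired embedding.

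Finally, a virtual splitting of the Birman exact sequence would embed a finite index subgroup of $\Map(N)$ in the mapping class group of a punctured surface.
\end{proof}

\end{document}
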